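\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{The sharp Besov threshold for uniqueness of Leray--Hopf solutions\\ to the hyperdissipative Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unforced Navier--Stokes equations on $\R^3$ with dissipation $(-\Delta)^\beta$, $1<\beta<\frac54$. We prove that Leray--Hopf solutions are locally unique for all data in $L^2\cap B^{-s}_{\infty,\infty}$ if and only if $s\le\frac{3\beta}{5-2\beta}$. This exponent lies strictly between $\beta$, the threshold for data of infinite energy, and $2\beta-1$, the exponent given by scaling. Beyond it, arbitrarily small data generate a continuum of solutions which, on an initial time interval, are smooth for $t>0$ and satisfy the energy equality. In particular, Leray--Hopf uniqueness fails for small subcritical data. We also determine the threshold in $B^{-s}_{p,\infty}$ for every $2\le p\le\infty$, endpoints included.
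\end{abstract}

\noindent{\sl Keywords:} Leray--Hopf solutions, non-uniqueness, weak--strong uniqueness, hyperdissipation.

\noindent{\sl AMS Subject Classification:} 35Q30, 76D03.

\tableofcontents

\section{Introduction}
We are concerned with the Cauchy problem
\begin{equation}\label{NS}
\partial_tu+\dv(u\otimes u)+(-\Delta)^\beta u+\nabla\pi=0,\qquad \dv u=0,\qquad u(0)=u_0
\end{equation}
on $\R^3$. The equations are preserved by
\begin{equation}\label{scale}
u(t,x)\mapsto\lambda^{2\beta-1}u(\lambda^{2\beta}t,\lambda x),
\end{equation}
so $B^{-s}_{p,q}$ is critical when $s=2\beta-1-\frac3p$ and subcritical for smaller $s$. A \emph{Leray--Hopf solution} is a distributional solution in $C_wL^2\cap L^2\dot H^\beta$ such that
\[
\|u(t)\|_{2}^2+2\int_0^t\|u\|_{\dot H^\beta}^2\le\|u_0\|_{2}^2\qquad\text{for all }t\ge0 .
\]
Leray's method \cite{Le} provides one for every divergence-free $u_0\in L^2$. It is unique if $\beta\ge\frac54$, by a theorem of Lions \cite{Li}. For smaller $\beta$, Zhou \cite{Zh} obtained criteria of Serrin type, which are conditions on the solution. We ask which conditions on the \emph{datum} guarantee uniqueness.

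Convex integration yields non-unique weak solutions for $\beta=1$ \cite{BV} and for $\beta<\frac54$ \cite{BCV,LT}, but outside the Leray--Hopf class. Within that class, Jia and \v Sver\'ak \cite{JS} reduced non-uniqueness to a spectral property of self-similar solutions. Using the vortex of Vishik \cite{Vi}, Albritton, Bru\'e and Colombo \cite{ABC} obtained non-uniqueness with a force, and Khor, Miao and Su \cite{KMS} extended this up to $\beta=\frac54$. For the unforced equations with $\beta=1$, Hou, Wang and Yang \cite{HWY} gave a computer-assisted proof and Hou, Qin, Song and Zhang \cite{HQSZ} an analytic one; see also \cite{CIJP}. In these works the datum or the force has a large singularity of critical strength.

Hyperdissipation produces ill-posedness that scaling does not predict. Cheskidov and Dai \cite{CD}, following Bourgain and Pavlovi\'c \cite{BP}, found norm inflation in the subcritical space $\dot B^{-\beta}_{\infty,\infty}$. Adapting the inverse cascade of Coiculescu and Palasek \cite{CP}, Chen, Liu and Yin \cite{CLY} proved that on the torus \eqref{NS} is locally well posed in $\dot B^{-s}_{\infty,\infty}$ for $s<\beta$, while small data in $B^{-s}_{\infty,1}$ can have two smooth solutions for every $s>\beta$. As they point out, their data have infinite energy. Their theorem therefore leaves open whether Leray--Hopf solutions can be non-unique for subcritical data, and where the threshold for such solutions lies. We answer both questions.

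\subsection{Main result}
Throughout the paper $1<\beta<\frac54$, and
\begin{equation}\label{exponents}
p_*\triangleq\frac3{\beta-1},\qquad s_p\triangleq\frac{3\beta}{5-2\beta}\Big(1-\frac2p\Big).
\end{equation}
We have $s_{p_*}=\beta=2\beta-1-\frac3{p_*}$. Also $s_\infty<2\beta-1$, which is equivalent to $(\beta-1)(4\beta-5)<0$. By linearity in $1/p$,
\begin{equation}\label{between}
\beta<s_p<2\beta-1-\tfrac3p\qquad\text{for }p_*<p\le\infty .
\end{equation}

\begin{theo}[Non-uniqueness]\label{T1}
There is a sequence of divergence-free fields $w^J$ with
\[
\lim_{J\to\infty}\big(\|w^J\|_{L^2}+\|w^J\|_{B^{-s}_{p,1}}\big)=0\qquad\text{for all }2\le p\le\infty,\ s>s_p,
\]
and with the following property. For every $J$ and every divergence-free $u_1\in L^2\cap L^\infty$, in particular for $u_1=0$, the datum $u_0=u_1+w^J$ has a continuum of Leray--Hopf solutions. For some $T>0$ they are all smooth on $(0,T]\times\R^3$, belong to $C([0,T];L^2)$ and satisfy the energy equality on $[0,T]$. No two of them agree on any interval $(0,t)$.
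\end{theo}

The exponent $s_p$ is optimal, and the endpoint belongs to the uniqueness side.

\begin{theo}[Uniqueness]\label{T2}
Let $p_*<p\le\infty$ and let $u_0\in L^2\cap B^{-s_p}_{p,\infty}$ be divergence-free, of any size. There is $T>0$ such that all Leray--Hopf solutions with datum $u_0$ coincide on $[0,T]$ and are smooth on $(0,T]\times\R^3$.
\end{theo}

We say that \emph{local uniqueness} holds for a datum if all its Leray--Hopf solutions agree on some interval $[0,T]$, $T>0$.

\begin{coro}[Classification]\label{C}
Let $2\le p\le\infty$ and $s\in\R$. Local uniqueness holds for every divergence-free datum in $L^2\cap B^{-s}_{p,\infty}(\R^3)$ if and only if
\[
p\le p_*\ \text{ and }\ s<2\beta-1-\tfrac3p,\qquad\text{or}\qquad p>p_*\ \text{ and }\ s\le s_p .
\]
\end{coro}

\begin{rema}
By \eqref{between}, Theorem \ref{T1} covers an open range of subcritical spaces for each $p>p_*$, as well as the critical ones. Taking for $u_1$ a frequency truncation of a given field shows that the data without uniqueness are dense among divergence-free fields in $L^2\cap B^{-s}_{p,1}$, $s>s_p$. For $\beta<s\le s_\infty$, on the other hand, Theorem \ref{T2} shows that the non-uniqueness found in \cite{CLY} has no counterpart in the Leray--Hopf class on $\R^3$. Our data are unbounded, and we make no claim about smooth data.
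\end{rema}

\subsection{Main idea of the construction}
\subsubsection{The threshold}
Consider a wave packet of unit energy, frequency $N$ and width $\lambda^{-1}\gg N^{-1}$. Its amplitude is $\lambda^{3/2}$ and it decays in time $N^{-2\beta}$. During that time its mean stress creates a velocity of size $\lambda^4N^{-2\beta}$ at frequency $\lambda$. This velocity has the critical size $\lambda^{2\beta-1}$ when $N^{2\beta}=\lambda^{5-2\beta}$, and then the amplitude of the packet is $N^{s_\infty}$.

For Theorem \ref{T2} we show that no datum of finite energy does better: the first Picard iterate is small in a critical norm. We then compare Leray--Hopf solutions through their rate of approach to the linear flow, as Barker \cite{Ba} did for $\beta=1$.

\subsubsection{Non-uniqueness}
We call a field \emph{discretely self-similar} (DSS) if it is invariant under \eqref{scale} for one factor $\lambda=K>1$. The proof of Theorem \ref{T1} has three steps.

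\textbf{(i)} We construct a linearly unstable DSS solution $U$. The planar vortex $|x|^{-2\beta}\cos(\nu\log|x|)x^\perp$ evolves by the linear flow. For large $\nu$ it has a long-wave instability of the kind known for Kolmogorov flow \cite{MS}. We remove its singular axis by a cut-off in a thin cone. Slender swirls are also used in \cite{HQSZ}, with a different instability and a quadratic transfer between scales.

\textbf{(ii)} The datum of $U$ is large and critical. We replace each of its dyadic pieces by a wave packet that creates this piece after a very short time. This use of the mean stress comes from \cite{CP,CLY}. There, each packet is in turn created by a finer one, and the energy is infinite. Here a single generation of packets suffices.

\textbf{(iii)} We correct the errors by a fixed point argument in which the unstable mode of $U$ is a free parameter, as in \cite{JS,ABC}.

\section{Preliminaries}
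\subsection{Function spaces}
Let $\Delta_j$ ($j\ge-1$) and $\dot\Delta_j$ ($j\in\mathbb Z$) be the usual Littlewood--Paley blocks. The norm of $B^{-s}_{p,q}$ is the $\ell^q$ norm of $2^{-js}\|\Delta_jf\|_p$, where $\|\cdot\|_p$ is the $L^p$ norm. Put
\[
D\triangleq(-\Delta)^\beta,\qquad\kappa\triangleq1-\frac1{2\beta},\qquad a\triangleq\frac{5-4\beta}{4\beta},\qquad q_0\triangleq\frac23p_*>8 .
\]
For a velocity $v$ and a stress $F$ we use the scale-invariant quantities
\[
[v]_q\triangleq t^{\kappa-\frac3{2\beta q}}\|v(t)\|_q,\qquad \{F\}_q\triangleq t^{2\kappa-\frac3{2\beta q}}\|F(t)\|_q .
\]
For $\sigma\ge0$ and $0<T\le\infty$, the Kato-type space $E^\sigma_q$ has the norm
\[
\|v\|_{E^\sigma_q}\triangleq\sup_{0<t<T}t^{-\sigma}\big([v]_q+[v]_\infty\big).
\]
These spaces increase with $q$. A field in $E_2^\sigma$ satisfies $\|v(t)\|_2\lesssim t^{a+\sigma}$.

\begin{defi}
For $q>2$, a field $v$ is \emph{$q$-tame} if $\|v(t)\|_q\lesssim t^{-\gamma}$ on $(0,T]$, $T\le1$, for some $\gamma<\min\{\frac12,\kappa(1-\frac2q)\}$.
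\end{defi}
Since $q_0<p_*$ and $\beta<\frac54$, fields in $E^0_{q_0}$ are $q_0$-tame. Since $s_{q_0}<\beta$ and $s_\infty<2\beta-1$, so are fields with $\|v(t)\|_{q_0}\lesssim t^{-s/2\beta}$ for all $s>s_{q_0}$.

\subsection{Notation and parameters}
With $\PP$ the Leray projection, let
\[
\mathcal DF(t)\triangleq-\int_0^te^{-(t-t')D}\PP\dv F(t')\,dt',\qquad \B(u,v)\triangleq\tfrac12\mathcal D(u\otimes v+v\otimes u).
\]
A \emph{mild solution} satisfies $u=e^{-tD}u_0+\B(u,u)$. We write $x=(x',z)$ and $r=|x'|$.

Four large parameters are chosen in the order $m,\nu,A,L$. The DSS factor is always $K\triangleq e^{2\pi/\nu}$, and $\tau\triangleq K^{2\beta}$. On $L^2(\R^d)$ we use the unitary dilation $\delta v\triangleq K^{d/2}v(K\,\cdot)$.

For a field $W$ that is bounded on compact time intervals, $S_W(t,t_0)$ is the propagator of
\begin{equation}\label{lin}
\partial_tv+Dv+\PP\dv(W\otimes v+v\otimes W)=0
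\end{equation}
on all of $L^2(\R^3;\mathbb C^3)$, with no divergence condition on $v$ or $W$. If $W$ does not depend on $z$, the Fourier transform in $z$ splits $S_W$ into propagators $S_W^{\xi}$, $\xi\in\R$, on $H\triangleq L^2(\R^2;\mathbb C^3)$. If $W$ is DSS, we put $\T_W\triangleq\delta S_W(\tau,1)$, so that $\T_W^n=\delta^nS_W(\tau^n,1)$.

\subsection{Organization of the paper}
Section \ref{S3} constructs the unstable solution. Section \ref{S4} constructs the initial data and estimates the residual, which is removed in Section \ref{S5}. The main results are proved in Section \ref{S6}. The appendices contain the linear estimates and a criterion for a mild solution to have finite energy.

\section{Construction of an unstable self-similar solution}\label{S3}
\begin{prop}\label{PU}
There is a divergence-free DSS datum $U_0\in C^\infty(\R^3\setminus\{0\})$ with a DSS mild solution $U\in E^0_3$ on $(0,\infty)$, such that $\T_U$ has an eigenvalue of modulus greater than $\tau^a$.
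\end{prop}

\subsection{The planar vortex}
In this subsection $x\in\R^2$. Set
\[
f(x)\triangleq|x|^{-2\beta+i\nu}x^\perp,\qquad V_0\triangleq A\re f,\qquad V\triangleq e^{-tD}V_0 .
\]
By symmetry $e^{-\nu^{-2\beta}D}f=\Omega(r)x^\perp$ for a smooth function $\Omega$. By homogeneity,
\begin{equation}\label{V}
V(t,x)=A\ell^{-2\beta}\Omega_\vartheta(r/\ell)\,x^\perp,\qquad\ell\triangleq\nu t^{1/2\beta},\quad\vartheta\triangleq\nu\log\ell,\quad\Omega_\vartheta\triangleq\re(e^{i\vartheta}\Omega).
\end{equation}
Let $\rho=\log r$ and $b(\rho)\triangleq r^{-2\beta}\exp(-r^{-2\beta})$. The function $b$ vanishes at $\pm\infty$ and its maximum is $1/e$.

\begin{lemm}\label{Lprofile}
As $\nu\to\infty$, $\Omega_\vartheta=b(\rho)\cos(\nu\rho+\vartheta)+o(1)$, uniformly in $\rho$ and $\vartheta$.
\end{lemm}
\begin{proof}
Let $G$ be the kernel of $e^{-D}$ and $G_\nu=\nu^2G(\nu\,\cdot)$, so that
\[
\Omega x^\perp=G_\nu*f=\int G(y)f(x-y/\nu)\,dy .
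\]
Fix $\eta>0$. For $r\ge\eta$ and bounded $y$ we have $f(x-y/\nu)=f(x)e^{-iy\cdot x/r^2}+o(1)$ uniformly. By \eqref{kernel}, the region $|y|\ge R$ contributes $O_\eta(R^{-2\beta}+\nu^{-2\beta})$. Hence $\Omega=r^{i\nu}b+o(1)$ uniformly on $r\ge\eta$.

For small $r$ we integrate by parts three times, using $y\cdot\nabla f=(1-2\beta+i\nu)f$. By \eqref{kernel} and $\nu|y|\lesssim\langle\nu x\rangle\langle\nu(x-y)\rangle$, for $k=0,1$,
\[
|\nabla^kG_\nu*f(x)|\lesssim\nu^{k-3}\langle\nu x\rangle^3\int\frac{\nu^2|y|^{1-2\beta}\,dy}{\langle\nu(x-y)\rangle^{2+2\beta}}\lesssim\nu^k(r+\nu^{-1})^{4-2\beta}.
\]
Use $k=0$ if $r\ge\nu^{-1}$. Otherwise use $k=1$ and $G_\nu*f(0)=0$. This gives $|\Omega|\lesssim(r+\nu^{-1})^{3-2\beta}$, and we let $\eta\to0$.
\end{proof}

For an integer $m\ge2$, let $H_m\subset L^2(\R^2)$ consist of the fields $v=\nabla^\perp(\psi e^{im\theta})$ with $\psi\in H^1(d\rho)$. On $H_m$ consider the linearized Euler operator
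\[
\mathcal L_\vartheta v\triangleq-\PP\big(\Omega_\vartheta x^\perp\cdot\nabla v+v\cdot\nabla(\Omega_\vartheta x^\perp)\big).
\]
Since $x^\perp\cdot\nabla v=imv+v^\perp$, this operator is bounded and norm-continuous in $\vartheta$. We have
\[
\re\langle\mathcal L_\vartheta v,v\rangle=-\re\int\partial_\rho\Omega_\vartheta\,v_r\overline{v_\theta},\qquad v_r=-im\psi e^{im\theta}/r,
\]
and $\partial_\rho\Omega_\vartheta$ vanishes at $\rho=\pm\infty$. By Rellich's theorem, $\mathcal L_\vartheta$ is the sum of a skew-adjoint and a compact operator. Off the imaginary axis, its spectrum thus consists of isolated eigenvalues of finite multiplicity.

\begin{lemm}\label{Lgap}
There are $m$, $\gamma>0$ and $\nu$ such that, for every $\vartheta$, the operator $\mathcal L_\vartheta$ has no spectrum on the line $\re\lambda=m\gamma$ and has an eigenvalue to the right of it.
\end{lemm}
\begin{proof}
Let $\im c>0$ and $\varpi=1-\Omega_\vartheta/c$, and let primes denote $\partial_\rho$. The number $-imc$ is an eigenvalue exactly when Rayleigh's equation
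\[
\varpi(\psi''-m^2\psi)=(\varpi''+2\varpi')\psi
\]
has a nonzero solution in $H^1$. We make the classical substitution $y_1=\psi/\varpi$ and put $y_2=\varpi^2(y_1'-y_1)$. The condition becomes that
\[
\mathcal A(c)\triangleq\partial_\rho-\begin{pmatrix}1&\varpi^{-2}\\(m^2-1)\varpi^2&-1\end{pmatrix}:\ H^{1/2}(\R)^2\to H^{-1/2}(\R)^2
\]
has a kernel. No derivative of $\Omega_\vartheta$ appears in $\mathcal A$. For $\varpi\equiv1$ the matrix has eigenvalues $\pm m$, and the operator is invertible.

Define $\bar{\mathcal A}(c)$ by replacing $\varpi^{\pm2}$ with the mean of $(1-c^{-1}b(\rho)\cos\phi)^{\pm2}$ over $\phi\in[0,2\pi]$. This is a compact perturbation of the operator with $\varpi\equiv1$, and it is invertible for large $|c|$. By the analytic Fredholm theorem it is invertible outside a discrete subset $Z$ of the upper half-plane.

We claim that $Z\ne\emptyset$ for large $m$. For $c=ih$, $h>0$, the means of $\varpi^{2}$ and $\varpi^{-2}$ are $1-b^2/2h^2$ and $(1+b^2/h^2)^{-3/2}$. So $\bar{\mathcal A}(ih)y=0$ is the Euler--Lagrange equation of
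\[
\int\Big(1+\frac{b^2}{h^2}\Big)^{3/2}|y_1'-y_1|^2+(m^2-1)\Big(1-\frac{b^2}{2h^2}\Big)|y_1|^2\,d\rho .
\]
The infimum of this form over $\|y_1\|_2=1$ is continuous in $h$. It is positive for $h=1$. For $h=\frac1{2e}$ it is negative once $m$ is large, because $1-b^2/2h^2$ is negative somewhere. Fix such an $m$. The infimum vanishes for some $h_0$, and it is then an eigenvalue, since the essential spectrum starts at $m^2$. Thus $c_0=ih_0\in Z$.

Choose $0<\gamma<h_0$ so that the line $\im c=\gamma$ misses $Z$. We claim that $\mathcal A(c)\to\bar{\mathcal A}(c)$ in operator norm as $\nu\to\infty$, uniformly in $\vartheta$ and in $\im c\ge\gamma$. It is enough to consider convergent sequences of $c$ and $\vartheta$, as both operators are close to the one with $\varpi\equiv1$ for large $|c|$. By Lemma \ref{Lprofile}, the coefficients differ by a uniformly small term plus a term that is $O(b)$ and tends to zero weakly-$*$. On a bounded interval, products of two functions from the unit ball of $H^{1/2}$ form a precompact subset of $L^1$. This proves the claim.

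For large $\nu$, therefore, $\mathcal A(c)$ is Fredholm of index zero for $\im c\ge\gamma$. It has a uniformly bounded inverse on the line $\im c=\gamma$ and on a small circle around $c_0$. If it were invertible inside the circle, the maximum principle would bound $\mathcal A(c_0)^{-1}$ uniformly, and $\bar{\mathcal A}(c_0)$ would be invertible. So $\mathcal A(c)$ has a kernel for some $c$ inside the circle.
\end{proof}

We now view $V$ as a horizontal field on $\R^3$ that does not depend on $z$. Let $\mu$ be the spectral radius of $\mathsf T\triangleq\delta S_V^0(\tau,1)$ on $H$.

\begin{lemm}\label{Lplanar}
If $A$ is large, then $\mu>K$.
\end{lemm}
\begin{proof}
We use an indefinite Lyapunov form, as in \cite{DK}. Let $M=\mathcal L_\vartheta-m\gamma$, and let $P\ne0$ be the finite-rank Riesz projection onto the spectrum of $M$ in the right half-plane. Define a self-adjoint operator $Q_\vartheta$ on $H_m$ by
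\[
\langle Q_\vartheta v,v\rangle=\int_{-\infty}^0\|e^{tM}Pv\|_2^2\,dt-\int_0^\infty\|e^{tM}(1-P)v\|_2^2\,dt .
\]
It is norm-continuous and periodic in $\vartheta$, and positive on the range of $P$. Moreover,
\[
2\re\langle Q_\vartheta Mv,v\rangle=\|Pv\|_2^2+\|(1-P)v\|_2^2\ge\tfrac12\|v\|_2^2 .
\]
Since $e^{t\mathcal L_\vartheta}$ is unitary modulo compact operators, $Q_\vartheta+(2m\gamma)^{-1}$ is compact. We approximate it, uniformly in $\vartheta$, by a self-adjoint finite-rank operator that is smooth and periodic in $\vartheta$ and has its range in a fixed finite-dimensional subspace of $H_m\cap C_c^\infty$. The modified $Q_\vartheta$ still has a positive direction and satisfies the last inequality with $\frac14$ in place of $\frac12$. It does not depend on $A$.

The propagator $S_V^0$ preserves $H_m$. Write a solution as $\ell^{-1}v(\vartheta,x/\ell)$. By \eqref{V},
\[
\partial_\vartheta v=c_\nu(A\mathcal L_\vartheta-D)v+\nu^{-1}(1+x\cdot\nabla)v,\qquad c_\nu=2\beta\nu^{-1-2\beta}.
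\]
We differentiate $\mathsf q=\langle Q_\vartheta v,v\rangle$. In the part $-(2m\gamma)^{-1}\|v\|_2^2$, the dissipation makes a nonnegative contribution and the dilation makes none. In the finite-rank part both contribute $O(\|v\|_2^2)$, as does $\partial_\vartheta Q_\vartheta$. Hence
\[
\mathsf q'\ge2c_\nu Am\gamma\,\mathsf q+(\tfrac14c_\nu A-C)\|v\|_2^2,
\]
with $C$ independent of $A$. For large $A$ the last term is nonnegative. Starting from $\mathsf q>0$, and noting that $\vartheta$ increases by $2\pi$ in each period, we get $\mu\ge e^{2\pi c_\nu Am\gamma}$.
\end{proof}

\subsection{The three-dimensional solution}
Fix $A$ as in Lemma \ref{Lplanar}. In the rest of this section, constants are independent of $L$ unless indicated, and $o(1)$ refers to $L\to\infty$. Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty]$. Set
\[
U_0(x)\triangleq\chi(Lr/|z|)\,V_0(x'),\qquad\bar U\triangleq e^{-tD}U_0 .
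\]
The datum $U_0$ is DSS and smooth away from the origin. Both fields are axisymmetric pure swirls, hence divergence-free. Since $|U_0|\le C_L|x|^{1-2\beta}$, we have $\bar U\in E_3^0$.

The derivative $\partial_zU_0$ is supported in $Lr\le|z|\le2Lr$ and is $O(|z|^{-1}r^{1-2\beta})$. Its $L^1$ norm on $\{r\le\eta\}$ is $O(\eta^{3-2\beta})$, and its $L^2$ norm on $\{r\ge\eta\}$ is $O_\eta(L^{-1/2})$. Therefore
\[
\epsilon_L\triangleq\|\partial_zU_0\|_{L^1+L^2}=o(1).
\]
Using $|U_0|\le Ar^{1-2\beta}$ and \eqref{kernel} for $t\in[1,\tau]$, and then self-similarity, we obtain for all $t>0$
\begin{equation}\label{Ubar}
\|\bar U\|_\infty+\|r\nabla\bar U\|_\infty\lesssim t^{-\kappa},\qquad\|\partial_z\bar U\|_\infty\lesssim\epsilon_Lt^{-1},\qquad\|\partial_z\bar U\|_2\lesssim\epsilon_Lt^{a+\kappa-1}.
\end{equation}

\begin{lemm}\label{Laxi}
For large $L$, every divergence-free axisymmetric solution of \eqref{lin} with $W=\bar U$ satisfies $\|v(t)\|_2\lesssim(t/t_0)^{a/2}\|v(t_0)\|_2$ for $t\ge t_0$.
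\end{lemm}
\begin{proof}
We may take $v$ real. For a divergence-free axisymmetric field $g$ we have $\partial_r(rg_r)=-r\partial_zg_z$, so Hardy's inequality gives $\|g_r/r\|_2\lesssim\|\partial_zg\|_2$. Since
\[
(g\cdot\nabla\bar U)\cdot g=g_\theta\big(g_r\,r\partial_r(\bar U_\theta/r)+g_z\partial_z\bar U_\theta\big),
\]
\eqref{Ubar} implies, for large $L$,
\begin{equation}\label{prod}
\Big|\int(g\cdot\nabla\bar U)\cdot g\Big|\le Ct^{-\kappa}\|\partial_zg\|_2\|g\|_2+\frac{C\epsilon_L}t\|g\|_2^2\le\frac1t\int\Big(\frac a4+C_1\zeta^2\Big)|\hat g|^2d\xi .
\end{equation}
Here $\zeta=t^{1/2\beta}\xi_3$ and the Fourier transform is unitary. Because $\beta>1$, there is a smooth even function $\Phi$, constant for large $|\zeta|$, with
\[
\tfrac1{2\beta}\zeta\Phi'(\zeta)\ge C_1\zeta^2-\tfrac12|\zeta|^{2\beta}.
\]
Let $\hat g=e^{-\Phi(\zeta)}\hat v$, so that $\|g\|_2\sim\|v\|_2$. This multiplier is a constant plus a convolution in $z$ with a Schwartz kernel of width $t^{1/2\beta}$. By \eqref{Ubar}, its commutator with $\bar U$ has norm $O(\epsilon_Lt^{-\kappa})$ on $L^2$. Consequently
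\[
\frac12\frac d{dt}\|g\|_2^2+\|g\|_{\dot H^\beta}^2+\frac1{2\beta t}\int\zeta\Phi'|\hat g|^2\le\Big|\int(g\cdot\nabla\bar U)\cdot g\Big|+C\epsilon_Lt^{-\kappa}\|g\|_2\|\nabla g\|_2 .
\]
The last term is at most $\frac12\|g\|^2_{\dot H^\beta}+o(1)t^{-1}\|g\|_2^2$. With \eqref{prod} we get $\frac d{dt}\|g\|_2^2\le at^{-1}\|g\|_2^2$.
\end{proof}

\begin{lemm}\label{Lexact}
For large $L$ there is a DSS mild solution $U$ with datum $U_0$ and $\|U-\bar U\|_{E^0_2}\lesssim\epsilon_L$ on $(0,\infty)$.
\end{lemm}
\begin{proof}
With $\pi=\int_r^\infty\bar U_\theta^2\,dr'/r'$ we have $\dv(\bar U\otimes\bar U)=\nabla\pi-\partial_z\pi\,e_z$. By Hardy's inequality and \eqref{Ubar},
\[
\|\partial_z\pi\|_2\lesssim\|\bar U\|_\infty\|\partial_z\bar U\|_2\lesssim\epsilon_Lt^{a-1}.
\]
Since $a>0$ and $\frac3{4\beta}<1$, it follows that $\|\B(\bar U,\bar U)\|_{E_2^0}\lesssim\epsilon_L$. By Lemmas \ref{Laxi} and \ref{Linv}, the operator $1-2\B(\bar U,\cdot)$ has a right inverse $\mathcal R$ on the divergence-free axisymmetric fields in $E^0_2$, bounded uniformly in $L$. By \eqref{bil}, the map
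\[
v\mapsto\mathcal R\big(\B(\bar U,\bar U)+\B(v,v)\big)
\]
is a contraction on a ball of radius $O(\epsilon_L)$. It commutes with \eqref{scale} for $\lambda=K$, so its fixed point is DSS. Take $U=\bar U+v$.
\end{proof}

Recall that $U_0=V_0$ for $r\ge|z|/L$ and $U_0=0$ for $r\le|z|/2L$. Together with \eqref{kernel} and Lemma \ref{Lexact}, this gives, for fixed $\eta\in(0,1)$ and uniformly for $t$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{zones}
\sup_{|z|\le\eta L}|U-V|\lesssim\eta^{3-2\beta}+o(1),\qquad\sup_{|z|\ge L/\eta}|U|\lesssim\eta^{2\beta-1}+o(1).
\end{equation}

\subsection{Persistence of the instability}
The operator $\T_U$ does not converge to $\T_V$ in norm. We therefore work with a weak and a strong norm, in the spirit of Keller and Liverani \cite{KL}. The first step is an upper bound with the planar growth rate.

\begin{lemm}\label{Lupper}
For each $\mu_1>\mu$ there is $C$ such that $\|\T_V^n\|+\|\T_U^n\|\le C\mu_1^n$ for all $n\ge0$ and all large $L$.
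\end{lemm}
\begin{proof}
Fix $\mu<\mu_2<\mu_1$ and an equivalent norm on $H$ in which $\mathsf T$ has norm less than $\mu_2$. Freeze $U$ at height $\zeta$ by setting $U^\zeta(t,x')=U(t,x',\zeta)$. By self-similarity, $\delta^nS^\xi_{U^\zeta}(\tau^n,1)$ is the product of the factors
\[
\delta S^{\xi_i}_{U^{\zeta_i}}(\tau,1),\qquad\xi_i=K^i\xi,\quad\zeta_i=K^{-i}\zeta,\quad0\le i<n .
\]
These factors are uniformly bounded. By \eqref{zones} and Lemma \ref{Llocal}, we can fix $\eta$ so that the following holds for large $L$.
\begin{itemize}
\item If $|\xi_i|\le\eta$ and $|\zeta_i|\le\eta L$, the factor is close to $\mathsf T$, and its norm is at most $\mu_2$ in the equivalent norm.
\item If $|\xi_i|\ge1/\eta$ or $|\zeta_i|\ge L/\eta$, the factor is close to the contraction obtained for $W=0$, and its usual norm is at most $\mu_2$.
\end{itemize}
The indices of the first kind are consecutive. The number of indices of neither kind is bounded in terms of $\eta$ and $K$. Hence $\|S_{U^\zeta}(\tau^n,1)\|\le C\mu_2^n$, with $C$ independent of $n,\zeta,L$. The same argument bounds $\T_V^n$.

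Now fix $n$ and let $v(t)=S_U(t,1)v_0$. Take $\varphi\in C_c^\infty(-1,1)$ with $\|\varphi\|_2=1$, and put $\varphi_\zeta(z)=R^{-1/2}\varphi((z-\zeta)/R)$ with $R=\epsilon_L^{-1/2}$. The map $v\mapsto\varphi_\zeta v$ is an isometry from $L^2_x$ to $L^2_{\zeta,x}$. For any kernel $k$, Minkowski's inequality gives
\[
\|\varphi_\zeta(k*F)-k*(\varphi_\zeta F)\|_{L^2_{\zeta,x}}\lesssim R^{-1/2}\big\||x|^{1/2}k\big\|_1\|F\|_2 .
\]
By \eqref{kernel} this applies to both kernels in \eqref{volterra}. On the support of $\varphi_\zeta$ we also have $|U-U^\zeta|\lesssim R\epsilon_L$, by \eqref{Ubar} and Lemma \ref{Lexact}. So on $[1,\tau^n]$ the field $\varphi_\zeta v$ solves \eqref{volterra} with $W=U^\zeta$ and $F=0$, up to an error $o(1)\|v_0\|_2$ in $L^\infty_tL^2_{\zeta,x}$. Gronwall's lemma yields $\|\T_U^n\|\le C\mu_2^n+o(1)$. Choose $n$ with $C\mu_2^n<\mu_1^n$, then $L$ large, and use submultiplicativity.
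\end{proof}

\begin{proof}[Proof of Proposition \ref{PU}]
Let $\|v\|_Y=\|v\|_2+\|zv\|_2$ and $\Pi v=\int v\,dz\in H$. Then
\[
\|\Pi v\|^2\lesssim\|v\|_2\|v\|_Y,\qquad\Pi\T_V=\mathsf T_1\Pi,\quad\mathsf T_1\triangleq K^{-1/2}\mathsf T .
\]
The spectral radius of $\mathsf T_1$ is $\lambda=\mu K^{-1/2}>K^{1/2}$. Choose $\mu_1>\mu$ so that $\gamma\triangleq\mu_1/K<\lambda$.

\emph{Step 1: estimates in $Y$.} By Lemma \ref{Llocal}, $\|z\T_Uv-K^{-1}\T_U(zv)\|_2\lesssim\|v\|_2$. Iterating and using Lemma \ref{Lupper},
\begin{equation}\label{weight}
\|z\T_U^nv\|_2\lesssim\gamma^n\|zv\|_2+\sum_{i<n}\gamma^{n-i}\|\T_U^iv\|_2 .
\end{equation}
By \eqref{zones}, $\langle z\rangle^{-1}(U-V)\to0$ uniformly on compact time intervals. For fixed $n$ this gives $\|(\T_U^n-\T_V^n)v\|_2\le o(1)\|v\|_Y$. Both operators are bounded on $Y$, so
\begin{equation}\label{mean}
\|\Pi\T_U^nv-\mathsf T_1^n\Pi v\|\le o(1)\|v\|_Y .
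\end{equation}
Fix $\varphi_0\in C_c^\infty(\R)$ with integral one. By Hardy's inequality, $v=\varphi_0(z)\Pi v+\partial_zg$ with $\|g\|_2\lesssim\|v\|_Y$. We have $\T_V^i\partial_zg=K^{-i}\partial_z\T_V^ig$, and $\partial_z\T_V$ is bounded on $L^2$. Hence
\[
\|\T_V^iv\|_2\le C\gamma^i\|v\|_Y+C\mu_1^i\|\Pi v\| .
\]
Inserting this in \eqref{weight}, we find for fixed $n\ge1$
\begin{equation}\label{LY}
\|\T_U^nv\|_Y\le\big(Cn\gamma^n+o(1)\big)\|v\|_Y+C_n\|\Pi v\|,
\end{equation}
with $C$ independent of $n$.

\emph{Step 2: an invariant cone.} By Lemma \ref{Llocal}, the spectrum of $\mathsf T_1$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. Let $P$ be the Riesz projection onto those of modulus $\lambda$, and let $P'=1-P$. Choose $\lambda_1<\lambda$ larger than $\gamma$, $K^{1/2}$ and the spectral radius of $\mathsf T_1P'$. Fix $n$ so that $Cn\gamma^n\le\frac12\lambda_1^n$ in \eqref{LY} and, for all $g\in H$,
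\[
\|\mathsf T_1^nPg\|\ge4\lambda_1^n\|Pg\|,\qquad\|\mathsf T_1^nP'g\|\le\lambda_1^n\|P'g\| .
\]
Take $M\ge2C_n\lambda_1^{-n}$ so large that the cone
\[
\mathcal C=\{v\in Y:\ \|P'\Pi v\|\le\|P\Pi v\|,\ \ \|v\|_Y\le M\|P\Pi v\|\}
\]
contains a nonzero element. Finally, fix $L$ large. For $v\in\mathcal C$ and $v'=\T_U^nv$, \eqref{mean} and \eqref{LY} give
\[
\|P\Pi v'\|\ge2\lambda_1^n\|P\Pi v\|,\qquad\|P'\Pi v'\|\le2\lambda_1^n\|P\Pi v\|,\qquad\|v'\|_Y\le2M\lambda_1^n\|P\Pi v\| .
\]
Thus $v'\in\mathcal C$, and $\|\T_U^{kn}v\|_Y\gtrsim\lambda_1^{kn}$ for all $k$ if $v\ne0$.

If the spectral radius of $\T_U$ on $L^2$ were less than $\lambda_1$, this growth would contradict \eqref{weight}. So it is at least $\lambda_1>K^{1/2}>K^{(5-4\beta)/2}=\tau^a$. By Lemma \ref{Llocal} it is attained at an eigenvalue.
\end{proof}

\section{Construction of the principal part}\label{S4}
From now on $U$ is fixed, and constants may depend on it.

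\subsection{Construction of the initial data}
Let
\[
\lambda_j\triangleq2^j,\qquad N_j\triangleq j^{-1}\lambda_j^{\frac{5-2\beta}{2\beta}} .
\]
Since $\frac{5-2\beta}{2\beta}>1$, there are $J_0$ and $\theta\in(0,1)$ such that $N_{j+1}\ge2N_j$ and $\lambda_j\le N_j^{1-\theta}$ for $j\ge J_0$.

Put $U_j=\dot\Delta_jU_0$ and $R_j=\nabla\Delta^{-1}U_j+(\nabla\Delta^{-1}U_j)^\top$ for $j\ge J_0$, so that $\dv R_j=U_j$. Because $|\nabla^kU_0|\lesssim_k|x|^{1-2\beta-k}$, the fields $2^{(1-2\beta)j}(\dot\Delta_jU_0)(2^{-j}\cdot)$, $j\in\mathbb Z$, are bounded in the Schwartz class. In particular
\[
R_j(x)=\lambda_j^{2\beta-2}\widetilde R_j(\lambda_jx),\qquad\{\widetilde R_j\}\text{ bounded in the Schwartz class}.
\]

We use the standard decomposition of a stress into rank-one terms. Let $e_1,\dots,e_6$ be the unit vectors along $(1,\pm1,0)$, $(1,0,\pm1)$ and $(0,1,\pm1)$. The matrices $e_l\otimes e_l$ form a basis of the symmetric matrices and sum to $2\,\mathrm{Id}$. Let $\mathsf c_l$ be the coordinate functionals of this basis. With $\Theta=C\langle x\rangle^{-4}$ and $C$ large, the functions
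\[
a_{jl}\triangleq\Theta\big(2-4\Theta^{-2}\mathsf c_l(\widetilde R_j)\big)^{1/2}
\]
are bounded in every $W^{k,q}$, $1\le q\le\infty$, uniformly in $j$. They satisfy
\begin{equation}\label{nash}
\sum_la_{jl}^2\,e_l\otimes e_l=4(\Theta^2\mathrm{Id}-\widetilde R_j).
\end{equation}
Choose unit vectors $k_l\perp e_l$, no two of them parallel, and $\epsilon_0>0$ much smaller than $1$ and than $\min_{l\ne l'}|k_l\pm k_{l'}|$. Let $\tilde a_{jl}$ be a smooth truncation of $a_{jl}$ to frequencies $|\xi|\le\epsilon_0N_j/\lambda_j$.

\begin{defi}
For $J\ge J_0$ we set
\[
w^J\triangleq\sum_{j\ge J}w_j^0,\qquad w^0_j\triangleq N_j^\beta\lambda_j^{\beta-1}\,\PP\sum_{l=1}^6\tilde a_{jl}(\lambda_jx)\cos(N_jk_l\cdot x)\,e_l .
\]
\end{defi}

\begin{prop}\label{Pdata}
As $J\to\infty$, $w^J\to0$ in $L^2$ and in $B^{-s}_{p,1}$ for all $2\le p\le\infty$ and $s>s_p$. Moreover, $e^{-tD}w^J$ is $q_0$-tame.
\end{prop}
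\begin{proof}
The field $w_j^0$ has frequencies of size $N_j$, and
\[
\|w_j^0\|_p\lesssim N_j^\beta\lambda_j^{\beta-1-3/p}.
\]
For $p=2$ the right side equals $j^{-\beta}$, which is summable. In general it is at most $j^CN_j^{s_p}$, because $\beta+\frac{2\beta}{5-2\beta}(\beta-1-\frac3p)=s_p$. This proves the convergence. It also gives $\|e^{-tD}w^J\|_{q_0}\lesssim t^{-s/2\beta}$ for all $s>s_{q_0}$.
\end{proof}

\subsection{Estimates on the residual}
The next proposition says that the self-interaction of the packets reproduces the linear part of $U$, with a gain of a power of $t$.

\begin{prop}\label{Pres}
Let $w=e^{-tD}w^J$ and $T=1$. There is $\sigma_1>0$ such that
\[
w\in E^{\sigma_1}_{2q_0},\qquad\B(w,w)-\bar U\in E^{\sigma_1}_{q_0}.
\]
\end{prop}
\begin{proof}
Write $\Lambda=t^{-1/2\beta}$ and
\[
X_j(\alpha,\alpha')=(N_j/\Lambda)^\alpha(\lambda_j/\Lambda)^{\alpha'}e^{-c(N_j/\Lambda)^{2\beta}},
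\]
where $c>0$ may change from line to line. The $N_j$ are lacunary and $\lambda_j/\Lambda\le\Lambda^{-\theta}(N_j/\Lambda)^{1-\theta}$, so
\begin{equation}\label{sum}
\sum_jX_j(\alpha,\alpha')\lesssim t^{\theta\alpha'/2\beta}\qquad\text{for }\alpha\ge0,\ \alpha'>0 .
\end{equation}

Let $w_j=e^{-tD}w_j^0$. Expanding the symbol of $e^{-tD}\PP$ to first order at $N_jk_l$, and using $e_l\perp k_l$, we get
\[
w_j=N_j^\beta\lambda_j^{\beta-1}\re\sum_lb_{jl}(t,\lambda_jx)e^{iN_jk_l\cdot x},\qquad\|b_{jl}-e^{-N_j^{2\beta}t}a_{jl}e_l\|_q\lesssim\frac{\lambda_j}{N_j}e^{-cN_j^{2\beta}t}
\]
for $1\le q\le\infty$. Here $b_{jl}$ has frequencies at most $\epsilon_0N_j/\lambda_j$. In particular $[w_j]_q\lesssim X_j(\beta,\beta-1-\frac3q)$. Since $2q_0>p_*$, the first assertion follows from \eqref{sum}.

By \eqref{nash},
\[
w_j\otimes w_j+\sum_{J\le i<j}(w_i\otimes w_j+w_j\otimes w_i)=F_j^0+F_j^1+F_j^2,
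\]
where
\[
F_j^0=2N_j^{2\beta}e^{-2N_j^{2\beta}t}\big(\lambda_j^{2\beta-2}\Theta^2(\lambda_jx)\mathrm{Id}-R_j\big).
\]
The term $F_j^1$ is the error made in replacing $b_{jl}$ by its leading part in the non-oscillating products $\frac12\re(b_{jl}\otimes\overline{b_{jl}})$. The term $F_j^2$ collects all other products. By the choice of $k_l$ and $\epsilon_0$, it has frequencies of size $N_j$.

\textbf{The term $F^0_j$.} The multiple of the identity is removed by $\PP\dv$. An integration by parts in time gives
\begin{align*}
\mathcal DF_j^0&=\int_0^te^{-(t-t')D}\,2N_j^{2\beta}e^{-2N_j^{2\beta}t'}U_j\,dt'\\
&=e^{-tD}U_j-e^{-2N_j^{2\beta}t}U_j-\mathcal D\big(e^{-2N_j^{2\beta}t}DR_j\big).
\end{align*}
Here
\[
[e^{-2N_j^{2\beta}t}U_j]_q\lesssim X_j(0,2\beta-1-\tfrac3q),\qquad\{e^{-2N_j^{2\beta}t}DR_j\}_q\lesssim X_j(0,4\beta-2-\tfrac3q).
\]
The second arguments are positive for $q\ge3$. By \eqref{sum} and Lemma \ref{Lheat}, $\sum_j(\mathcal DF_j^0-e^{-tD}U_j)\in E_3^\sigma$ for some $\sigma>0$.

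\textbf{The term $F^1_j$.} We have $\{F_j^1\}_q\lesssim X_j(2\beta-1,2\beta-1-\frac3q)$. In the same way, $\mathcal D\sum_jF_j^1\in E_3^\sigma$.

\textbf{The term $F^2_j$.} We have $\|F_j^2\|_q\lesssim N_j^{2\beta}\lambda_j^{2\beta-2-3/q}e^{-cN_j^{2\beta}t}$. On frequencies of size $N_j$, the operator $e^{-tD}\PP\dv$ has norm $O(N_je^{-cN_j^{2\beta}t})$ on every $L^q$. Hence
\[
[\mathcal DF_j^2]_q\lesssim X_j(1,2\beta-2-\tfrac3q).
\]
Since $q_0>p_*/2$, \eqref{sum} gives $\sum_j\mathcal DF_j^2\in E^\sigma_{q_0}$.

\textbf{Low frequencies.} The remaining part $\sum_{j<J}e^{-tD}\dot\Delta_jU_0$ of $\bar U$ is bounded in $L^3\cap L^\infty$. So it also lies in $E_3^\sigma$ for small $\sigma>0$. Adding the four contributions proves the second assertion.
\end{proof}

\section{Construction of the perturbation}\label{S5}
\begin{prop}\label{Ppert}
Let $u_0\in L^2$ be divergence-free and $h=e^{-tD}u_0$. Suppose that, on $(0,1]$ and for some $\sigma_1>0$, there is a field $w\in E^{\sigma_1}_{2q_0}$ such that $h$ and $w$ are $q_0$-tame and
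\[
g\triangleq h-w+\B(w,w)-\bar U\in E^{\sigma_1}_{q_0}.
\]
Then $u_0$ has a continuum of Leray--Hopf solutions with the properties listed in Theorem \ref{T1}.
\end{prop}
\begin{proof}
Let $\K=2\B(U,\cdot)$. Since $U=\bar U+\B(U,U)$, the field $u=U+w+v$ is a mild solution with datum $u_0$ exactly when
\begin{equation}\label{veq}
(1-\K)v=g+\K w+2\B(w,v)+\B(v,v).
\end{equation}

\emph{The kernel of $1-\K$.} By Proposition \ref{PU}, $\T_U\phi_0=\lambda_0\phi_0$ for some $\phi_0\ne0$, where $|\lambda_0|=\tau^{a+\sigma_0}$ and $\sigma_0>0$. The values $\phi(\tau^n)=\lambda_0^n\delta^{-n}\phi_0$, $n\in\mathbb Z$, define a solution of \eqref{lin} with $W=U$ on $(0,\infty)$. By Lemma \ref{Llocal} and scaling, $\phi\in E_2^{\sigma_0}$. Letting $t_0\to0$ in \eqref{volterra} gives $\phi=\K\phi$. We replace $\phi$ by its real or imaginary part, whichever is nonzero. By forward uniqueness for \eqref{lin}, it does not vanish identically on any interval $(0,T)$.

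\emph{A right inverse.} The spectrum of $\T_U$ outside the closed unit disc is discrete. So we can choose $0<\sigma<\min\{\sigma_0,\sigma_1\}$ such that it misses the circle of radius $\tau^{a+\sigma}$. Lemma \ref{Linv} gives a right inverse $\mathcal R$ of $1-\K$ on $E_2^\sigma$. Since $U\in E_3^0\subset E_6^0$, \eqref{bil} shows that $\K$ maps $E^\sigma_\infty$ to $E_3^\sigma$ and $E_3^\sigma$ to $E_2^\sigma$. Thus
\[
\widetilde{\mathcal R}\triangleq1+\K+\mathcal R\K^2
\]
is a right inverse of $1-\K$ on $E^\sigma_{q_0}$, bounded uniformly in $T\le1$.

\emph{The fixed point.} For $\epsilon\in[0,1]$ consider
\begin{equation}\label{fix}
v=\epsilon\phi+\widetilde{\mathcal R}\big(g+\K w+2\B(w,v)+\B(v,v)\big).
\end{equation}
We have $\frac1{2q_0}+\frac1{q_0}=\frac9{4p_*}>\frac2{p_*}$. So \eqref{bil} gives
\[
\|\B(w,v)\|_{E^\sigma_{q_0}}\lesssim\|w\|_{E^0_{2q_0}}\|v\|_{E^\sigma_{q_0}},\qquad\|\B(v,v')\|_{E^\sigma_{q_0}}\lesssim\|v\|_{E^\sigma_{q_0}}\|v'\|_{E^\sigma_{q_0}}.
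\]
As $T\to0$, the norms of $\phi$, $g$ and $\K w$ in $E^\sigma_{q_0}$ tend to zero, and so does that of $w$ in $E^0_{2q_0}$. For small $T$, independent of $\epsilon$, the contraction principle yields a solution $v^\epsilon$ of \eqref{fix}, and hence of \eqref{veq}.

The mild solutions $u^\epsilon=U+w+v^\epsilon$ are $q_0$-tame, so Lemma \ref{Lenergy} applies to them. We continue each past $T$ by any Leray--Hopf solution with datum $u^\epsilon(T)$. Suppose that $u^\epsilon=u^{\epsilon'}$ on some interval $(0,t)$. Bounded mild solutions are unique, so they agree on $(0,T]$. Then \eqref{fix} gives $(\epsilon-\epsilon')\phi=0$ there, that is, $\epsilon=\epsilon'$.
\end{proof}

\section{Proof of the main results}\label{S6}
\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
The convergence of $w^J$ is Proposition \ref{Pdata}. Apply Proposition \ref{Ppert} with $u_0=u_1+w^J$ and $w=e^{-tD}w^J$. Then
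\[
g=e^{-tD}u_1+\B(w,w)-\bar U .
\]
The field $e^{-tD}u_1$ is bounded in $L^{q_0}\cap L^\infty$, so it lies in $E^{\sigma_1}_{q_0}$ for small $\sigma_1>0$. The other hypotheses follow from Propositions \ref{Pdata} and \ref{Pres}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Let $h=e^{-tD}u_0$ and $t\le1$. We have $\|h\|_p\lesssim t^{-s_p/2\beta}$ and $\|h\|_\infty\lesssim t^{-(s_p+3/p)/2\beta}$. Split $u_0$ into a band-limited part and a high-frequency part that is small in $L^2$, and interpolate between $L^2$ and $L^p$. This gives
\begin{equation}\label{littleo}
\|h(t)\|_q=o(t^{-s_q/2\beta})\quad\text{as }t\to0,\qquad2<q<p .
\end{equation}
Define $q_\pm$ by $\frac2{q_\pm}=\frac2{p_*}\mp\eta$, with $\eta>0$ so small that $q_->2$ and $q_+<\min\{p,2q_0\}$. By \eqref{between}, $h\in E^{\sigma}_{q_+}$ for some $\sigma>0$.

\emph{Step 1: the first iterate is small.} Since $s_{q_\pm}=\beta\pm\eta s_\infty$, \eqref{littleo} gives
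\[
\|h\otimes h(t)\|_{q_\pm/2}=o(t^{-1\mp\eta s_\infty/\beta}).
\]
Let $q\in\{q_0,\infty\}$ and $t_1=\frac12t^{3/(2s_\infty)}$. Then $t_1\le t/2$, because $s_\infty<\frac32$. In the integral defining $\B(h,h)(t)$, we estimate $h\otimes h$ in $L^{q_-/2}$ on $(0,t_1)$, in $L^{q_+/2}$ on $(t_1,t/2)$, and in $L^q$ on $(t/2,t)$. By \eqref{LpLq} and $1+\frac6{p_*}=2\beta-1$,
\[
[\B(h,h)]_q\le o(1)\Big(t^{-\frac{3\eta}{2\beta}}t_1^{\frac{\eta s_\infty}\beta}+t^{\frac{3\eta}{2\beta}}t_1^{-\frac{\eta s_\infty}\beta}\Big)+C\sup_{(t/2,t)}[h]_{2q}^2=o(1).
\]
So $\|\B(h,h)\|_{E^0_{q_0}}\to0$ as $T\to0$.

\emph{Step 2: existence.} Since $\frac1{q_+}+\frac1{q_0}>\frac2{p_*}$, \eqref{bil} and the contraction principle give a solution of
\[
v=\B(h,h)+2\B(h,v)+\B(v,v)
\]
in $E^0_{q_0}$ for small $T$. Given $\epsilon>0$, we may take $T$ so small that $u=h+v$ satisfies $\|u(t)\|_\infty\le\epsilon t^{-\kappa}$. Both $h$ and $u$ are $q_0$-tame. By Lemma \ref{Lenergy}, $u$ is a Leray--Hopf solution on $[0,T]$ that is smooth for $t>0$.

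\emph{Step 3: uniqueness.} Let $\tilde u$ be any Leray--Hopf solution with datum $u_0$, and put $y=\tilde u-h$. Test the equation for $\tilde u$ with $h$ on $(t_0,t)$, let $t_0\to0$, and combine the result with the energy inequalities for $\tilde u$ and $h$. This gives
\[
\tfrac12\|y(t)\|_2^2+\int_0^t\|y\|^2_{\dot H^\beta}\le\int_0^t\|\tilde u\|_2\|\nabla y\|_2\|h\|_\infty .
\]
Now $\|\nabla y\|_2\le\|y\|_2^{1-1/\beta}\|y\|_{\dot H^\beta}^{1/\beta}$ and $\|h\|_\infty\lesssim t^{\sigma-\kappa}$. By Young's inequality,
\[
\|y(t)\|_2^2\lesssim\|u_0\|_2^2\int_0^t\|h\|_\infty^{1/\kappa}\lesssim t^{\sigma/\kappa}.
\]
This applies to $u$ as well. Hence $d=\tilde u-u$ satisfies $M\triangleq\sup_{t\le T}t^{-\sigma/\kappa}\|d(t)\|_2^2<\infty$. Testing with $u$ instead of $h$ gives in the same way
\[
\tfrac12\|d(t)\|_2^2+\int_0^t\|d\|^2_{\dot H^\beta}\le\int_0^t\|d\|_2\|\nabla d\|_2\|u\|_\infty\le\int_0^t\|d\|^2_{\dot H^\beta}+C\epsilon^{1/\kappa}\int_0^t\|d(t')\|_2^2\,\frac{dt'}{t'} .
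\]
So $M\le2C\epsilon^{1/\kappa}\kappa\sigma^{-1}M$. If $\epsilon$ is small in terms of $\beta$ and $\sigma$, then $M=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C}}]
For $p>p_*$ the statement follows from Theorems \ref{T1} and \ref{T2}. Let $p\le p_*$.

Suppose that $s<2\beta-1-\frac3p$. For $q>p$ we have $B^{-s}_{p,\infty}\subset B^{-s'}_{q,\infty}$ with $s'=s+\frac3p-\frac3q$. If $q$ is slightly larger than $p_*$, then $s'<\beta<s_q$, and Theorem \ref{T2} applies.

Suppose that $s\ge2\beta-1-\frac3p$, and take $u_0=\sum_{j\ge0}\dot\Delta_jU_0$. Since $\|\dot\Delta_jU_0\|_q\lesssim2^{j(2\beta-1-3/q)}$ for all $q$, we have $u_0\in L^2\cap B^{-s}_{p,\infty}$ and $e^{-tD}u_0\in E^0_{q_0}$. Moreover, $e^{-tD}u_0-\bar U$ is bounded in $L^{q_0}\cap L^\infty$. So Proposition \ref{Ppert} applies with $w=0$.
\end{proof}

\appendix
\section{Heat estimates}
Let $G$ be the kernel of $e^{-D}$ on $\R^d$ and $\Gamma$ that of $e^{-D}\PP\dv$ on $\R^3$. A dyadic decomposition of the symbols near the origin gives the standard bounds
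\begin{equation}\label{kernel}
|\nabla^kG(x)|\lesssim_k\langle x\rangle^{-d-2\beta-k},\qquad|\Gamma(x)|\lesssim\langle x\rangle^{-4}.
\end{equation}
Thus, for $1\le q\le q'\le\infty$,
\begin{equation}\label{LpLq}
\|e^{-tD}\PP\dv F\|_{q'}\lesssim t^{-\frac1{2\beta}-\frac3{2\beta}(\frac1q-\frac1{q'})}\|F\|_q .
\end{equation}

\begin{lemm}\label{Lheat}
Let $1\le q<p_*/2$ and $\sigma\ge0$. If $\{F\}_q+\{F\}_\infty\le t^\sigma$, then $\|\mathcal DF\|_{E_q^\sigma}\lesssim1$, uniformly in $T$. Consequently
\begin{equation}\label{bil}
\|\B(u,v)\|_{E^{\sigma+\sigma'}_q}\lesssim\|u\|_{E^\sigma_{q_1}}\|v\|_{E^{\sigma'}_{q_2}}\qquad\text{if}\quad\frac2{p_*}<\frac1q=\frac1{q_1}+\frac1{q_2}\le1 .
\end{equation}
\end{lemm}
\begin{proof}
The condition $q<p_*/2$ means that $2\kappa-\frac3{2\beta q}<1$, so $\|F(t)\|_q$ is integrable at $t=0$. For $q'\in\{q,\infty\}$, apply \eqref{LpLq} from $L^q$ to $L^{q'}$ on $(0,t/2)$, and from $L^{q'}$ to $L^{q'}$ on $(t/2,t)$. H\"older's inequality then gives \eqref{bil}.
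\end{proof}

\section{The linearized equation}
We interpret \eqref{lin}, with an additional stress $F$, as
\begin{equation}\label{volterra}
v(t)=e^{-(t-t_0)D}v_0-\int_{t_0}^te^{-(t-t')D}\PP\dv(W\otimes v+v\otimes W+F)\,dt' .
\end{equation}

\begin{lemm}\label{Llocal}
Let $W$ be bounded on $[t_0,t_1]\times\R^3$. The following statements hold, with constants depending only on $t_1-t_0$ and $\|W\|_\infty$.
\begin{enumerate}
\item[(a)] For $v_0\in L^2$ and $F\in L^\infty_t(L^2\cap L^\infty)$, \eqref{volterra} has a unique solution in $C_tL^2$. It depends in a Lipschitz way on $W\in L^\infty$, and
\[
\|v(t)\|_2+(t-t_0)^{\frac3{4\beta}}\|v(t)\|_\infty\lesssim\|v_0\|_2+\|F\|_{L^\infty_t(L^2\cap L^\infty)}.
\]
\item[(b)] The operators $\nabla S_W(t_1,t_0)$ and $[z,S_W(t,t_0)]$ are bounded on $L^2$.
\item[(c)] If $W$ does not depend on $z$, then $S^\xi_W(t_1,t_0)$ is norm-Lipschitz in $\xi$ and in $W$. As $|\xi|\to\infty$, its norm tends to zero.
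\item[(d)] If $W\in L_t^\infty L^3(\R^3)$, then $S_W(t_1,t_0)-e^{-(t_1-t_0)D}$ is compact. The same holds for $S_W^0$ if $W\in L^\infty_tL^3(\R^2)$.
\end{enumerate}
In particular, outside the closed unit disc the spectra of $\T_U$ and $\mathsf T$ consist of isolated eigenvalues of finite multiplicity.
\end{lemm}
\begin{proof}
By \eqref{LpLq}, \eqref{volterra} is a Volterra equation with the integrable singularity $(t-t')^{-1/2\beta}$, in $L^2$ and in $L^\infty$. Since $\frac3{4\beta}<1$, (a) follows by iteration.

The operator $\nabla e^{-tD}\PP\dv$ has norm $O(t^{-1/\beta})$ on $L^2$, which is integrable. The symbols of $e^{-tD}$ and $e^{-tD}\PP\dv$ are Lipschitz in the frequency, uniformly for bounded $t$. This gives (b) and the continuity in (c). For large $|\xi|$, the Volterra kernel is small in $L^1_t$ and the free term is small at $t_1$, which completes (c).

For (d), multiplication by a function in $L^3$ followed by $e^{-tD}\PP\dv$ is a norm limit of Hilbert--Schmidt operators. The last assertion holds because both operators are compact perturbations of contractions.
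\end{proof}

\begin{lemm}\label{Linv}
Let $W\in E^0_\infty$ be real and DSS, and let $\sigma\ge0$. If $\T_W$ has no spectrum on the circle $|\lambda|=\tau^{a+\sigma}$, then $1-2\B(W,\cdot)$ has a real right inverse on $E_2^\sigma$, bounded uniformly in $T$.

If $W$ is axisymmetric, the same holds within the class of divergence-free axisymmetric fields. If $\|\T_W^n\|\le M\tau^{na/2}$ on that class, then for $\sigma=0$ and $T=\infty$ the right inverse commutes with \eqref{scale} for $\lambda=K$. Its norm is then bounded in terms of $K$, $M$ and $\|W\|_{E^0_\infty}$.
\end{lemm}
\begin{proof}
Let $f\in E_2^\sigma$, extended by zero for $t>T$. We look for a preimage $f+y$. The field $y$ should solve \eqref{volterra} with $F=W\otimes f+f\otimes W$ on each interval $[\tau^n,\tau^{n+1}]$, $n\in\mathbb Z$. For $y_n=\delta^ny(\tau^n)$ this means
\[
y_{n+1}=\T_Wy_n+d_n,\qquad\|d_n\|_2\lesssim\tau^{n(a+\sigma)}\|f\|_{E_2^\sigma},
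\]
where the bound follows from Lemma \ref{Llocal}(a) and scaling. Let $P_-$ and $P_+$ be the Riesz projections for the inside and the outside of the circle. Then
\[
y_n=\sum_{i<n}\T_W^{n-1-i}P_-d_i-\sum_{i\ge n}\T_W^{n-1-i}P_+d_i
\]
is a solution with $\|y_n\|_2\lesssim\tau^{n(a+\sigma)}\|f\|_{E^\sigma_2}$. Applying Lemma \ref{Llocal}(a) on $[\tau^{n-1},\tau^{n+1}]$ shows that $\|y\|_{E_2^\sigma}\lesssim\|f\|_{E_2^\sigma}$. Since $a>0$, we may let $t_0\to0$ in \eqref{volterra}, and we obtain $y=2\B(W,f+y)$. The remaining claims follow from the formula for $y_n$, in which $P_+=0$ under the last hypothesis.
\end{proof}

\section{Mild solutions of finite energy}
\begin{lemm}\label{Lenergy}
Let $u_0\in L^2$ be divergence-free, and let $u\in E^0_\infty$ be a mild solution on $(0,T]$. If $u$ and $h=e^{-tD}u_0$ are $q_0$-tame, then $u\in C([0,T];L^2)$, $u$ is smooth for $t>0$, and $u$ satisfies the energy equality on $[0,T]$.
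\end{lemm}
\begin{proof}
By interpolation with $L^2$, the field $h$ is $q$-tame for all $2<q\le q_0$. Suppose that $u$ is $q$-tame with exponent $\gamma$, where $4\le q\le q_0$. Since $2\gamma<1$, \eqref{LpLq} gives
\begin{equation}\label{boot}
\|u(t)-h(t)\|_{q/2}\lesssim t^{\kappa-2\gamma},\qquad2\gamma-\kappa<\min\{\tfrac12,\kappa(1-\tfrac4q)\}.
\end{equation}
If $q>4$, then $u$ is $\frac q2$-tame, and by interpolation it is tame for every exponent in $[\frac q2,q]$. After finitely many steps, $u$ is $4$-tame. Then \eqref{boot} shows that $u$ is bounded in $L^2$ and that $u(t)\to u_0$ in $L^2$.

On each interval $[t_0,T]$ with $t_0>0$, the field $u$ is a mild solution bounded in $L^2\cap L^\infty$. By the usual parabolic bootstrap it is smooth, with values in every $H^k$, for $t>0$. It therefore satisfies the energy equality on $[t_0,t]$, and we let $t_0\to0$.
\end{proof}

\begin{thebibliography}{99}
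\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022).
\bibitem{Ba} T. Barker, Uniqueness results for weak Leray--Hopf solutions of the Navier--Stokes system with initial values in critical spaces, J. Math. Fluid Mech. 20 (2018).
\bibitem{BP} J. Bourgain, N. Pavlovi\'c, Ill-posedness of the Navier--Stokes equations in a critical space in 3D, J. Funct. Anal. 255 (2008).
\bibitem{BCV} T. Buckmaster, M. Colombo, V. Vicol, Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, J. Eur. Math. Soc. 24 (2022).
\bibitem{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, Ann. of Math. 189 (2019).
\bibitem{CIJP} M. Cadiot, A. Ionescu, H. Jia, S. Palasek, On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier--Stokes equations, II, arXiv:2611.27984.
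\bibitem{CLY} Z. Chen, S. Liu, Z. Yin, Non-uniqueness for the hyperdissipative Navier--Stokes equations with arbitrarily small subcritical data, arXiv:2605.29934.
\bibitem{CD} A. Cheskidov, M. Dai, Norm inflation for generalized Navier--Stokes equations, Indiana Univ. Math. J. 63 (2014).
\bibitem{CP} M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, Invent. Math.
\bibitem{DK} Ju. L. Daleckii, M. G. Krein, Stability of Solutions of Differential Equations in Banach Space, Amer. Math. Soc., 1974.
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.
\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation, preprint, 2025.
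\bibitem{JS} H. Jia, V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, J. Funct. Anal. 268 (2015).
\bibitem{KL} G. Keller, C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa 28 (1999).
\bibitem{KMS} C. Khor, C. Miao, X. Su, Non-uniqueness of Leray--Hopf solutions to the forced fractional Navier--Stokes equations in three dimensions, up to the J. L. Lions exponent, Bull. Lond. Math. Soc. 55 (2023).
\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934).
\bibitem{Li} J.-L. Lions, Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires, Dunod, 1969.
\bibitem{LT} T. Luo, E. S. Titi, Non-uniqueness of weak solutions to hyperviscous Navier--Stokes equations: on sharpness of J.-L. Lions exponent, Calc. Var. Partial Differential Equations 59 (2020).
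\bibitem{MS} L. D. Meshalkin, Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, J. Appl. Math. Mech. 25 (1961).
\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, preprints, 2018.
\bibitem{Zh} Y. Zhou, Regularity criteria for the generalized viscous MHD equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).
\end{thebibliography}
\end{document}
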